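\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\En}{\mathcal{E}}
\newcommand{\Av}{\mathbb{E}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Poly}{\mathbf{P}}
\newcommand{\Var}{\operatorname{Var}}

\begin{document}

\title[Generalized cluster complexes and random flips]
{Generalized cluster complexes\\[.1in] and the speed of random flips}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the random walk by diagonal flips on the triangulations of a convex $n$-gon has relaxation time at least $c\,n^{1.759}$. This disproves the conjecture of D.~Aldous that the relaxation time has order $n^{3/2}$.

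The exponent $3/2$ fails for all the generalized cluster complexes of S.~Fomin and N.~Reading. For every $m\ge1$ and every irreducible finite root system $\Phi$ of rank $n$, the flip walk on the facets of $\Delta^m(\Phi)$ has relaxation time at least $c_m\,n^{3/2+1/85}$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The first part of this paper (Sections~\ref{sec:labeled}--\ref{sec:proof-main}) concerns the simple random walk on the graph of the $n$-dimensional associahedron. Its states are the triangulations of a convex $(n+3)$-gon, and each step flips a random diagonal. D.~Aldous~\cite{Aldous} conjectured that the relaxation time of this walk, the reciprocal of its spectral gap, has order $n^{3/2}$; see also \cite{AFST,CG}. We show that it is at least a constant times $n^{\theta}$, where
\[
\theta=\frac32+\frac{2}{1+3\sqrt5}=1.7594\ldots.
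\]
The same argument applies to the cyclohedron, with exponent $1.7154\ldots$.

The best earlier lower bound known to us has order $n^{3/2}$ and is due to M.~Molloy, B.~Reed, and W.~Steiger~\cite{MRS}, who also gave a polynomial upper bound. The upper bound on the mixing time was lowered to $O(n^5\log n)$ by L.~McShine and P.~Tetali~\cite{MT}, and to $O(n^3\log^3n)$ by D.~Eppstein and D.~Frishberg~\cite{EF}. More recently, V.~L.~Alev, D.~Frishberg, M.~Sarantis, and P.~Tetali~\cite{AFST} obtained $n^2$ times a power of $\log n$.

The second part (Sections~\ref{sec:marked}--\ref{sec:proof-general}) treats the generalized cluster complexes $\Delta^m(\Phi)$ of S.~Fomin and N.~Reading~\cite{FR}. The enumeration and topology of these complexes are well understood \cite{AT,DJV,FR}. Much less is known about how quickly flips move among their facets. Upper bounds were given in~\cite{EF} for type~$A$ and arbitrary $m$, and by W.~Chang, C.~Defant, and D.~Frishberg~\cite{CDF} for types $B$ and $D$ with $m=1$. We prove that, for every $m$ and in every type, the relaxation time exceeds $n^{3/2}$ by a power of the rank~$n$.

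Our test function is built one side of the polygon at a time, using J.-L.~R\'emy's procedure~\cite{Remy} for growing binary trees. If the function ignores each new side, one recovers the exponent $3/2$. We show that a local correction lowers its energy by a further fraction of order $1/k$ at the $k$th step. These savings multiply to a power of~$n$. The correction is analogous to a corrector in homogenization. Its cost is controlled by a discrete Bochner identity, of the kind used in~\cite{BCDP} to bound spectral gaps from the other side.

From~\cite{FR} we need the polygon models and the basic facts recalled in Section~\ref{sec:complexes}. The second part also uses standard singularity analysis~\cite[Chapter~VI]{FS}.

Section~\ref{sec:results} states the two theorems. Section~\ref{sec:labeled} describes how flips interact with the insertion of a side, and Section~\ref{sec:correction} proves the key inequality, which is iterated in Section~\ref{sec:proof-main}. A reader interested only in triangulations can stop there. Section~\ref{sec:marked} counts dissections with marked sides, and Section~\ref{sec:proof-general} uses these counts to carry the test function over to $\Delta^m(\Phi)$.

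\section{Generalized cluster complexes}
\label{sec:complexes}

Let $\Phi$ be an irreducible finite root system of rank $n$, and let $m\ge1$. Every facet of $\Delta^m(\Phi)$ has $n$ vertices, and every face of codimension~$1$ lies in $m+1$ facets \cite[Theorem~3.9, Proposition~3.10]{FR}. The \emph{exchange graph} $\Gamma^m(\Phi)$ has the facets as its vertices, two of them being joined when they share a face of codimension~$1$. It is regular of degree~$mn$.

We recall the models of \cite[Section~5]{FR}. Types $B_n$ and $C_n$ give isomorphic complexes. A diagonal of a regular polygon $\Poly$ is \emph{allowable} if the number of sides it cuts off is congruent to $1$ modulo~$m$.

In type $A_n$, the polygon has $M=(n+1)m+2$ sides. The faces are the sets of noncrossing allowable diagonals, so the facets are the dissections into $(m+2)$-gons.

In types $B_n$ and $D_n$, the polygon has $2M$ sides, where $M=nm+1$ and $M=(n-1)m+1$, respectively. The vertices of the complex are the diameters and the centrally symmetric pairs of other allowable diagonals. In type $D_n$ each diameter comes in two flavors. The faces are the sets of pairwise compatible vertices. Compatible means noncrossing, except for two diameters in type $D_n$, where the following rule applies \cite[Section~5.3 and the proof of Lemma~9.1]{FR}.

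\begin{itemize}
\item[(D)] Fix a flavored diameter $\delta$, and number the vertices of $\Poly$ counterclockwise, starting with $0$ at an end of $\delta$. For $0<i<M$, exactly one flavor $\delta_i$ of the diameter at $i$ is compatible with $\delta$. For $i<j$, the diameters $\delta_i$ and $\delta_j$ are compatible if and only if the remainder of $i-1$ modulo $m$ is at least that of $j-1$. The other flavor of $\delta$ is compatible with $\delta$ and with no~$\delta_i$.
\end{itemize}

In each model there is an automorphism of the complex that moves diagonals by the elementary rotation of $\Poly$. Put $x_0=m^m/(m+1)^{m+1}$. By \cite[Theorem~8.5]{FR} and Stirling's formula, the number of facets satisfies
\begin{equation}
\label{eq:facets}
N(A_n,m)\asymp x_0^{-n}n^{-3/2},\qquad
N(B_n,m)\asymp N(D_n,m)\asymp x_0^{-n}n^{-1/2}.
\end{equation}
Throughout, $m$ is fixed. Implied constants and the positive constants $c,C$ may depend on~$m$.

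\section{Relaxation times}
\label{sec:results}

For real functions on the vertices of a finite graph $\Gamma$, we take inner products, norms, and variances with respect to the uniform probability measure. The \emph{Laplacian} and the \emph{energy} of a function $g$ are
\begin{align*}
Lg(T)&=\sum_{T'\sim T}\bigl(g(T)-g(T')\bigr),\\
\En(g)&=\langle g,Lg\rangle=\frac1{|\Gamma|}\sum_{\{T,T'\}}\bigl(g(T)-g(T')\bigr)^2.
\end{align*}
The last sum is over the edges of $\Gamma$, and $|\Gamma|$ is the number of vertices. Let $\lambda(\Gamma)$ be the minimum of $\En(g)/\Var(g)$ over nonconstant $g$. The \emph{relaxation time} of the simple random walk on $\Gamma^m(\Phi)$ is
\[
t(\Phi,m)=\frac{mn}{\lambda(\Gamma^m(\Phi))}\ \ge\ \frac12 .
\]

\begin{theorem}
\label{th:main}
There is a constant $c>0$ such that, for all $n$,
\[
t(A_n,1)\ge c\,n^{\theta_A},\qquad t(B_n,1)\ge c\,n^{\theta_B},
\]
where
\[
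\theta_A=\frac32+\frac{2}{1+3\sqrt5}>1.759,\qquad
\theta_B=\frac32+\frac{8}{17+9\sqrt5}>1.715 .
\]
\end{theorem}

\begin{theorem}
\label{th:general}
For each $m\ge1$ there is a constant $c>0$ such that
\[
t(\Phi,m)\ge c\,n^{3/2+1/85}
\]
for every irreducible finite root system $\Phi$ of rank $n$.
\end{theorem}

The proofs are in Sections~\ref{sec:proof-main} and~\ref{sec:proof-general}. By a standard inequality \cite[Section~12.2]{LP}, the same lower bounds hold for the mixing times of the lazy walks.

\begin{remark}
The edge expansion of the associahedron is at least $c/(\sqrt n\log n)$ \cite{EF}. Thus the indicator function of a set can improve the bound $n^{3/2}$ by at most a logarithm, and Theorem~\ref{th:main} cannot be proved by exhibiting a bottleneck.
\end{remark}

\begin{remark}
We do not claim that these exponents are sharp, and we have made no attempt to optimize the number $1/85$. Together with \cite{AFST}, Theorem~\ref{th:main} places the limit points of $\log t(A_n,1)/\log n$ in the interval $[\theta_A,2]$. It would be interesting to know whether the limit exists, and whether it is the same for all $m$ and all classical types.
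\end{remark}

\section{Labeled triangulations}
\label{sec:labeled}

For $k\ge3$, let $\T_k$ be the set of triangulations of a $(k+1)$-gon whose sides are labeled bijectively by $0,1,\dots,k$, taken up to rotation. An \emph{edge} of $T\in\T_k$ is a side or a diagonal; there are $2k-1$ of them. Two edges are \emph{adjacent} if they belong to a common triangle.

We make $\T_k$ into a graph in two ways. In each, certain edges $f$ of $T$ are \emph{movable}, and the neighbors of $T$ are the results $T^f$ of flipping them. To avoid confusion, the edges of the graph $\T_k$ are called \emph{flips}.

\subsection*{Case $A$}
The movable edges are the diagonals, flipped in the usual way. The components of $\T_k$ correspond to the cyclic orders of the labels. Each is a copy of $\Gamma^1(A_{k-2})$.

\subsection*{Case $B$}
The diagonals are movable as before, and so is the side~$0$. The triangle on the side $0$ has a triangulated polygon, possibly a single side, attached to each of its other two edges. The \emph{root flip} interchanges these two polygons without reflecting them.

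Gluing two copies of $T$ along the side $0$ by a half-turn gives a centrally symmetric triangulation of a $2k$-gon, and the root flip becomes the flip of its diameter. So the components of $\T_k$ correspond to the cyclic orders of $1,\dots,k$. Each is a copy of $\Gamma^1(B_{k-1})$.

\medskip

A \emph{flag} of $T$ is a pair $(v,e)$, where $e$ is an edge and $v$ is an end of $e$. In both cases, each edge $e\ne f$ and its two flags are carried from $T$ to $T^f$ in the evident way.

Given a flag, split the vertex $v$ in two and open $e$ into a triangle. Its third edge is a new side of the polygon, which we label $k+1$. If $e$ is a side, its outer copy keeps its label. Denote the result by $(T,v,e)\in\T_{k+1}$. Contracting the side $k+1$ reverses the construction, so every element of $\T_{k+1}$ arises exactly once. This is R\'emy's bijection~\cite{Remy}, and it gives
\[
|\T_{k+1}|=(4k-2)\,|\T_k|.
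\]

\begin{lemma}
\label{lem:flips}
The neighbors of $(T,v,e)$ in $\T_{k+1}$ are:
\begin{enumerate}
\item[(a)] $(T^f,v,e)$, for each movable edge $f\ne e$ of $T$;
\item[(b)] $(T,v,e')$, for each edge $e'$ that contains $v$ and is adjacent to $e$;
\item[(c)] in Case $B$, if $e$ is the side $0$ and $w$ is its other end, $(T,w,e)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Flipping $f\ne e$ commutes with opening $e$, which gives (a). Next, let $e=vw$, and let $v$ split into $v'$ and $v''$. The copies of $e$ that are diagonals correspond to the triangles $vww'$ of $T$ containing $e$. Such a copy, say $v''w$, separates the triangles $v'v''w$ and $v''ww'$. Flipping it produces $v'ww'$ and $v'v''w'$, which is the result of opening $e'=vw'$. This gives (b). Finally, if $e$ is the side $0$, the root flip moves the new side to the other end of $e$, which gives (c).
\end{proof}

\begin{definition}
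\label{def:sigma}
We define $\sigma:\T_k\to\{1,-1\}$ as follows. In Case $A$, contract all sides other than $0,1,2,3$ to obtain a triangulated quadrilateral. Put $\sigma=1$ if its diagonal contains the counterclockwise end of the side $0$. In Case $B$, put $\sigma=1$ if the label $1$ precedes the label $2$ when reading counterclockwise from $0$. In both cases, $\sigma(T,v,e)=\sigma(T)$.
\end{definition}

We write $\En_k$ for the energy on $\T_k$.

\begin{example}
\label{ex:naive}
Each flip of $\T_k$ lifts to $4k-4$ flips of $\T_{k+1}$ of the form (a). Flips of the forms (b) and (c) preserve $\sigma$. Hence
\[
\En_{k+1}(\sigma)=\frac{4k-4}{4k-2}\,\En_k(\sigma),
\qquad\text{and so}\qquad
\En_k(\sigma)\asymp k^{-1/2}.
\]
This is the source of the exponent $3/2$.
\end{example}

\section{A local correction}
\label{sec:correction}

Let $g$ be a function on $\T_k$. Put $d_e(T)=g(T)-g(T^e)$ if $e$ is movable, and $d_e(T)=0$ otherwise. Writing $\Av$ for the average over $T\in\T_k$, we have
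\[
Lg=\sum_e d_e,\qquad 2\,\En_k(g)=\Av\sum_e d_e^2 .
\]
The flip of $e$ is not available at $(T,v,e)$. We take advantage of this by moving the value of the function away from $g(T^e)$. For a real number $a$, define $g_a$ on $\T_{k+1}$ by
\[
g_a(T,v,e)=g(T)+a\,d_e(T).
\]
Put
\[
q=2+6\sqrt5\ \text{ in Case $A$},\qquad q=\tfrac12(17+9\sqrt5)\ \text{ in Case $B$}.
\]

\begin{proposition}
\label{prop:step}
For every $g$ and $a$,
\begin{equation}
\label{eq:energy}
(4k-2)\,\En_{k+1}(g_a)\le(4k-4-8a+qa^2)\,\En_k(g)+4a(1+a)\,\|Lg\|^2
\end{equation}
and
\begin{equation}
\label{eq:distance}
\|g_a-\sigma\|^2=\|g-\sigma\|^2+\frac{4a\,\langle Lg,g-\sigma\rangle+4a^2\,\En_k(g)}{4k-2}.
\end{equation}
\end{proposition}

\begin{proof}
Formula \eqref{eq:distance} follows by expanding the square, since each edge has two flags.

To prove \eqref{eq:energy}, write $\En=\En_k(g)$. For a movable edge $f$ and any edge $e\ne f$, put
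\[
h_{ef}(T)=d_e(T)-d_e(T^f).
\]
Apply Lemma~\ref{lem:flips}. The flips (c) preserve $g_a$, and the flips (b) over $T$ correspond to the unordered pairs of adjacent edges. Therefore
\begin{equation}
\label{eq:expand}
(4k-2)\,\En_{k+1}(g_a)
=\Av\sum_{f\text{ movable}}\ \sum_{e\ne f}(d_f+a\,h_{ef})^2
+a^2\,\Av\!\!\sum_{\{e,f\}\text{ adjacent}}\!\!(d_e-d_f)^2 .
\end{equation}
In the first term, the factor $2$ for the two flags of $e$ has canceled the factor $\frac12$ for counting each flip from both ends.

Define
\[
P=\Av\sum d_ed_f,\qquad H=\Av\sum h_{ef}^2,
\]
where the sums run over ordered pairs of adjacent movable edges. Define $P'$ and $H'$ in the same way, using distinct nonadjacent movable edges. Then
\begin{equation}
\label{eq:L2}
\|Lg\|^2=2\En+P+P'.
\end{equation}

Flipping $f$ is an involution that changes the sign of $d_f$. Hence
\[
\Av\sum_{e\ne f}d_f\,h_{ef}=2\,\Av\sum_{e\ne f}d_fd_e=2(P+P').
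\]
An edge is adjacent to at most four others, so the last term of \eqref{eq:expand} is at most $a^2(8\En-P)$. Thus \eqref{eq:expand} is at most
\begin{equation}
\label{eq:middle}
(4k-4)\En+4a(P+P')+a^2(H+H'+8\En-P).
\end{equation}

Starting from $T$ and two movable edges, flip the two edges alternately. This traces a cycle in $\T_k$. It has length $4$ if the edges are not adjacent, length $5$ if they are adjacent diagonals, and length $6$ if they are adjacent and one is the side $0$. We evaluate $P,P',H,H'$ cycle by cycle, omitting the common factor $1/|\T_k|$.

Consider a $4$-cycle with successive values $g_1,\dots,g_4$, and put $u=g_1-g_2+g_3-g_4$. It contributes $8u^2$ to $H'$. Its contribution to $P'$ is
\[
2\sum_i(g_i-g_{i-1})(g_i-g_{i+1})=2u^2 .
\]
Hence $H'=4P'$. Using \eqref{eq:L2} to eliminate $P'$, we rewrite \eqref{eq:middle} as
\begin{equation}
\label{eq:reduced}
(4k-4-8a)\,\En+4a(1+a)\,\|Lg\|^2+a^2(H-5P).
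\end{equation}

It remains to show that $H-5P\le q\,\En$. Consider a cycle of length $\ell\in\{5,6\}$ with successive values $g_i$, and put $x_i=g_{i+1}-g_i$. At the vertex $i$, the two relevant numbers $d_e$ are $x_{i-1}$ and $-x_i$. So the cycle contributes
\[
\sum_{i\bmod\ell}\Bigl(2(x_{i-1}+x_{i+1})^2+10\,x_{i-1}x_i\Bigr)
\]
to $H-5P$. This circulant quadratic form has eigenvalues
\[
8\cos^2\varphi+10\cos\varphi,\qquad \varphi=2\pi j/\ell .
\]
Since $\sum x_i=0$, the value $j=0$ does not occur. For $\ell=5$, the remaining eigenvalues are $\frac12(1\pm3\sqrt5)$. For $\ell=6$, they are $7$, $-3$, and $-2$. With $\beta=\frac12(1+3\sqrt5)$, the contribution is therefore at most $\beta\sum x_i^2$ for a pentagon, and at most $7\sum x_i^2$ for a hexagon.

The flip of $f$ lies on one such cycle for each movable edge adjacent to $f$. In Case $A$, it lies on at most four pentagons, and $4\beta=q$. In Case~$B$, the flip of a diagonal lies on at most four cycles, at most one of them a hexagon, while a root flip lies on at most two hexagons. Here $\max(3\beta+7,14)=q$. Summing over all flips gives $H-5P\le q\,\En$.
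\end{proof}

\begin{example}[$k=3$]
In Case $A$, take $g=\sigma$. Then $\En_3(g)=2$, $\|Lg\|^2=4$, and $H=P=0$, so \eqref{eq:reduced} equals $16+16a^2$. Each component of $\T_4$ is a pentagon on which $g_a$ takes the values $1,\,1+2a,\,1,\,-1,\,-1$, up to an overall sign. This gives $10\,\En_4(g_a)=16+16a^2$ directly.
\end{example}

In this example the correction gains nothing, because $\|Lg\|^2$ is too large. It helps when $g$ is nearly harmonic, which we arrange next.

\section{Proof of Theorem~\ref{th:main}}
\label{sec:proof-main}

Put $z=\frac12+\frac4q$. Then $1+z$ equals $\theta_A$ in Case $A$ and $\theta_B$ in Case $B$.

\begin{proposition}
\label{prop:slow}
For each $\eta>0$ there is a constant $C_\eta$ with the following property. For every $k\ge3$, some function $g:\T_k\to[-1,1]$ satisfies
\[
\|g-\sigma\|\le\eta,\qquad \En_k(g)\le C_\eta\,k^{-z}.
\]
\end{proposition}

\begin{proof}
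By Example~\ref{ex:naive}, we can choose $k_0\ge3$ with $\En_{k_0}(\sigma)\le\eta^2/8$. For $k<k_0$, take $g=\sigma$. For $k\ge k_0$, define
\[
\mu_{k_0}=1,\qquad \mu_{k+1}=\Bigl(1-\frac{4z}{4k-2}\Bigr)\mu_k .
\]
Then $\mu_{k+1}\ge\mu_k/2$, and $\mu_k=O(k^{-z})$ with a constant depending on $k_0$. Let
\[
J_k=\min_g\Bigl(\|g-\sigma\|^2+\frac{\En_k(g)}{\mu_k}\Bigr).
\]
The minimizer $g$ is unique. It takes values in $[-1,1]$, since truncation increases neither term. It satisfies
\[
Lg=\mu_k(\sigma-g).
\]
In particular, $\|Lg\|^2=\mu_k^2\|g-\sigma\|^2$ and $\langle Lg,g-\sigma\rangle\le0$.

Apply Proposition~\ref{prop:step} to this $g$ with $a=4/q$. We have
\[
4k-4-8a+qa^2=4k-2-4z,\qquad 4a(1+a)\le2,\qquad 4a^2\le1.
\]
With $\varepsilon_k=\mu_k/(4k-2)$, we obtain
\begin{align*}
\frac{\En_{k+1}(g_a)}{\mu_{k+1}}&\le\frac{\En_k(g)}{\mu_k}+4\varepsilon_k\,\|g-\sigma\|^2,\\
\|g_a-\sigma\|^2&\le\|g-\sigma\|^2+\varepsilon_k\,\frac{\En_k(g)}{\mu_k}.
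\end{align*}
Adding these gives $J_{k+1}\le(1+4\varepsilon_k)J_k$.

Since $\mu_k-\mu_{k+1}=4z\varepsilon_k\ge2\varepsilon_k$, we have $\sum_{k\ge k_0}4\varepsilon_k\le2$. Consequently, for all $k\ge k_0$,
\[
J_k\le\exp(2)\,J_{k_0}\le\exp(2)\,\En_{k_0}(\sigma)\le\eta^2 .
\]
The minimizer thus has $\|g-\sigma\|\le\eta$ and $\En_k(g)\le\eta^2\mu_k$.
\end{proof}

We also need to know that $\sigma$ is far from constant on a positive fraction of the components. The next lemma is stated for all $m$, for later use.

\begin{lemma}
\label{lem:spread}
In the model for $\Delta^m(A_n)$, with $n$ large, choose distinct sides $s_0,s_1,s_2,s_3$ uniformly at random. With probability at least $c$, the following holds. For each of the two ways to divide these sides into cyclically consecutive pairs, a fraction at least $c$ of the facets contain a diagonal separating the pairs.
\end{lemma}

\begin{proof}
Let $\gamma=1/(4m+8)$. Every facet has a region none of whose edges cuts off more than $M/2$ sides. One of these $m+2$ edges is a diagonal cutting off an arc of between $4\gamma M$ and $M/2$ sides.

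With probability bounded below, the four sides are placed as follows. They occur in the order $s_0,s_1,s_2,s_3$. The distances from $s_0$ to $s_1$ and from $s_1$ to $s_2$ lie between $\gamma M$ and $\frac32\gamma M$. The side $s_3$ is within $\gamma M/4$ of the point opposite $s_1$.

Rotate the facet so that the arc ends in the second half of the gap from $s_1$ to $s_2$. The arc then contains $s_0$ and $s_1$, but neither $s_2$ nor $s_3$. At least $\gamma M/3$ of the $M$ rotations have this effect. Rotation permutes the facets, so a fraction at least $\gamma/3$ of them separate $\{s_0,s_1\}$ from $\{s_2,s_3\}$. The other division is symmetric.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
We may assume that $k$ is large. Let $\Pi$ be the orthogonal projection that averages a function over each component of $\T_k$. We claim that
\[
\|\sigma-\Pi\sigma\|\ge c_0
\]
for an absolute constant $c_0>0$. In Case $A$, this follows from Lemma~\ref{lem:spread} with $m=1$. In Case $B$, the position of the diameter is uniform on each component. So $\sigma$ takes each of its values with probability at least $1/3$ whenever the labels $1$ and $2$ are at cyclic distance at least $k/3$. This happens for a fraction of the components that is bounded below.

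Take $g$ from Proposition~\ref{prop:slow} with $\eta=c_0/2$. Then $\|g-\Pi g\|\ge c_0/2$. All components are copies of one graph $\Gamma$, namely $\Gamma^1(A_{k-2})$ or $\Gamma^1(B_{k-1})$. Averaging the inequality $\lambda(\Gamma)\Var\le\En$ over the components gives
\[
\lambda(\Gamma)\,\frac{c_0^2}{4}\le\En_k(g)\le C\,k^{-z}.
\]
The degree of $\Gamma$ is at least $k-2$, so its relaxation time is at least $c\,k^{1+z}$.
\end{proof}

\section{Marked dissections}
\label{sec:marked}

Let $\Phi$ be of type $A_n$, $B_n$, or $D_n$. We use Case $A$ of the graph $\T_k$ in the first type, and Case $B$ in the other two.

A \emph{dissection} is a set of noncrossing allowable diagonals of $\Poly$. In types $B_n$ and $D_n$, we require it to be centrally symmetric and to contain no diameter. In these types, sides, diagonals, and regions are identified with their images under the half-turn, so that in every type there are $M$ sides. The \emph{central region} is then a $2w$-gon with $w=jm+1$ for some $j\ge1$. In type $A_n$, all regions count as noncentral and we put $w=1$. The \emph{weight} of a dissection is $w^{2m+6}$.

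A dissection is \emph{full} if its noncentral regions are $(m+2)$-gons. A \emph{pointed} dissection has one distinguished \emph{active} region, which is either the central region or a noncentral $(2m+2)$-gon; all its other noncentral regions are $(m+2)$-gons. For a face $X$ of $\Delta^m(\Phi)$, let $D(X)$ be the dissection formed by its diagonals, omitting the diameters in types $B_n$ and~$D_n$.

\begin{lemma}
\label{lem:fibers}
If $X$ is a facet, then $D(X)$ is full. If $\{X,X'\}$ is an edge of $\Gamma^m(\Phi)$, then the two exchanged vertices lie in the same region of $D(X\cap X')$, and making this region active gives a pointed dissection. The number of facets or edges that give a specified full or pointed dissection is at most $C$ times its weight.
\end{lemma}

\begin{proof}
The first assertion follows from maximality. The two exchanged vertices are incompatible, so they lie in the same region. That region contains at most one diagonal of $D(X)$, and all other regions are regions of $D(X)$. This proves the second assertion.

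The last assertion is clear in type $A_n$. In the other types, we claim that at most $Cw^{m+1}$ facets have a specified $D(X)$. In type $B_n$, we need only choose a diameter of the central region. In type $D_n$, the diameters of $X$ form a maximal compatible set among the $2w$ flavored diameters of that region. Choose one of them, $\delta$, and apply the rule (D). Either the set consists of the two flavors of $\delta$, or its other members are diameters $\delta_i$ with weakly decreasing remainders. In the latter case, maximality implies that the set is determined by its first member with each remainder. There are at most $(w+1)^m$ choices for these, which proves the claim.

Finally, given the pointed dissection, there are at most $Cw^2$ choices for each of $D(X)$ and $D(X')$. Hence there are at most $Cw^{m+3}$ choices for each of $X$ and $X'$.
\end{proof}

A \emph{marking} assigns labels to distinct sides of $\Poly$. The labels are $0,\dots,k$ in type $A_n$, and $1,\dots,k$ in the other types. Contract all unmarked sides. Each diagonal of a dissection $D$ becomes a point, a side, or a diagonal of the smaller polygon, possibly a diameter. The resulting diagonals form a face $\tau(D)$ of $\Delta^1(A_{k-2})$ or $\Delta^1(B_{k-1})$. We call this face, with the labels on its sides, the \emph{reduction} of $D$. Thus reductions of codimension $0$ are elements of $\T_k$, and reductions of codimension $1$ correspond to flips of~$\T_k$.

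An edge of a region \emph{survives} if a marked side lies on it or beyond it. A noncentral region with $r$ surviving edges contracts to an $r$-gon, which is degenerate if $r\le2$. Its \emph{defect} is $\max(r-3,0)$. A central region with $r$ pairs of surviving edges contracts to a $2r$-gon, which is a diameter if $r=1$. Its \emph{defect} is $r-1$. The codimension of $\tau(D)$ is the sum of the defects. A marked pointed dissection is \emph{visible} if its active region has positive defect.

The \emph{mass} of a set of marked dissections is its total weight, divided by $N(\Phi,m)$ and by the number of markings of $\Poly$. If a condition involves only some of the marks, then its mass can be computed after forgetting the others.

\begin{lemma}
\label{lem:mass}
\
\begin{enumerate}
\item[(i)] For fixed $k$ and $d$, the full marked dissections whose reduction has codimension $d$ have mass $O(n^{-d/2})$. The same holds for visible pointed dissections.
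\item[(ii)] The mass of the full marked dissections with reduction $T$ is the same for all $T\in\T_k$.
\item[(iii)] For a flip $\rho$ of $\T_k$, let $p_\rho$ be the mass of the visible pointed dissections with reduction $\rho$. Then $p_\rho$ depends on $\rho$ only through whether it is a root flip.
\end{enumerate}
\end{lemma}

\begin{proof}
We count marked dissections up to rotation; each rotation class has $M$ members. In the generating functions, a noncentral $(jm+2)$-gon receives the factor $x^j$, and so does a central region with $w=jm+1$. The coefficient we need is that of $x^{n+1}$, $x^n$, or $x^{n-1}$, according to the type.

The series $G=1+xG^{m+1}$ counts the unmarked dissections that can be attached to an edge. Put $y=xG^m$, so that $G=1/(1-y)$ and $x=y(1-y)^m$. Fix a reduction $\tau$ of codimension $d$ and, in the pointed case, the region of $\tau$ that is active. A marked dissection with these data is assembled from the following independent pieces.

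Each noncentral $r$-gon of $\tau$ comes from a region with $s$ edges, where $s=2m+2$ if it is active and $s=m+2$ otherwise. We choose the positions of the surviving edges relative to one of them, and attach unmarked dissections to the others. This gives the factor
\[
\binom{s-1}{r-1}\,x^{(s-2)/m}\,G^{s-r}.
\]

In types $B_n$ and $D_n$, the central region, with $r$ pairs of surviving edges, similarly gives the factor
\[
G^{1-r}\sum_{j\ge1}(jm+1)^{2m+6}\binom{jm}{r-1}\,y^j .
\]

Finally, $\tau$ has $2k-1-d$ sides and diagonals. Each comes from a possibly empty chain of $(m+2)$-gons with exactly two surviving edges. Such a chain gives the factor
\[
S=\frac1{1-(m+1)y}.
\]

The product of these factors depends only on the sizes and kinds of the regions of $\tau$. This proves (ii) and (iii).

The product is $S^{2k-1-d}$ times a rational function of $y$ with no pole in $|y|<1$. The series $y(x)$ has a unique dominant singularity, of square-root type, at $x_0$, where $y=1/(m+1)$. Hence $S$ has order $(1-x/x_0)^{-1/2}$ there. By the transfer theorem \cite[Chapter~VI]{FS}, the required coefficient is
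\[
O\bigl(x_0^{-n}\,n^{k-3/2-d/2}\bigr).
\]
By \eqref{eq:facets}, the product of $N(\Phi,m)$ and the number of markings, divided by $M$, has order $x_0^{-n}n^{k-3/2}$ in all three types. For fixed $k$ there are finitely many $\tau$, so (i) follows.
\end{proof}

We now let $k$ grow. The constants in the next lemma do not depend on $k$ or $n$.

\begin{lemma}
\label{lem:uniform}
Let $8\le k<M$.
\begin{enumerate}
\item[(i)] The full marked dissections with a given reduction $T\in\T_k$ have mass at most $C/|\T_k|$.
\item[(ii)] The full marked dissections whose reduction has positive codimension have mass at most $Ck^4n^{-1/2}$.
\item[(iii)] For every flip $\rho$ of $\T_k$, we have $p_\rho\le Ck^{1/2}n^{-1/2}/|\T_k|$.
\item[(iv)] The visible pointed dissections whose reduction has codimension at least $2$ have mass at most $Ck^8/n$.
\end{enumerate}
\end{lemma}

\begin{proof}
The total mass of the full marked dissections is independent of $k$. It is $O(1)$ by Lemma~\ref{lem:mass}(i) with $k=3$. So (i) follows from Lemma~\ref{lem:mass}(ii).

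If a region has positive defect, then it still does when only four suitable marks are kept. Likewise, a visible pointed dissection of total defect at least $2$ retains both properties when only eight suitable marks are kept. Parts (ii) and (iv) follow by summing Lemma~\ref{lem:mass}(i) over all sets of four and eight marks, respectively.

For (iii), fix a flip $\rho_0$ of $\T_3$ of the same kind as $\rho$, that is, a root flip or the flip of a diagonal. By repeated use of Lemma~\ref{lem:flips}(a), it lifts to
\[
\prod_{j=3}^{k-1}(4j-4)\asymp k^{-1/2}\,|\T_k|
\]
flips of $\T_k$ of that kind. Each is the reduction of visible pointed dissections of total mass $p_\rho$, by Lemma~\ref{lem:mass}(iii). When the marks greater than $3$ are forgotten, all these dissections remain visible and have reduction~$\rho_0$. By Lemma~\ref{lem:mass}(i), their combined mass is $O(n^{-1/2})$.
\end{proof}

\section{Proof of Theorem~\ref{th:general}}
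\label{sec:proof-general}

\begin{proof}[Exceptional and dihedral types]
The rank is at most $8$ and $t(\Phi,m)\ge\frac12$, so these types affect only the constant.
\end{proof}

\begin{proof}[Classical types]
We may assume that $n$ is large. Put $k=\lceil n^{1/17}\rceil$. Take $g:\T_k\to[-1,1]$ from Proposition~\ref{prop:slow}, for a small constant $\eta$ to be chosen below.

Choose a marking uniformly at random, and let $\Av$ now denote the average over markings. For a face $X$ of $\Delta^m(\Phi)$, write $\tau(X)=\tau(D(X))$. For a facet $X$, let $F(X)$ be the mean of $g$ over the elements of $\T_k$ that contain $\tau(X)$. For each marking, $F$ is a function on $\Gamma^m(\Phi)$ with values in $[-1,1]$. Hence
\begin{equation}
\label{eq:poincare}
\lambda(\Gamma^m(\Phi))\ \Av\Var(F)\le\Av\,\En(F).
\end{equation}

We first bound the energy. Consider an edge $\{X,X'\}$ and its pointed dissection. If this is not visible, then the exchanged vertices add nothing to the reduction, and $F(X)=F(X')$. If it is visible and its reduction is a flip $\rho=\{T,T'\}$, then both $F(X)$ and $F(X')$ lie between $g(T)$ and $g(T')$. In the remaining case we use $|F(X)-F(X')|\le2$. Lemmas~\ref{lem:fibers} and~\ref{lem:uniform} give
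\begin{align*}
\Av\,\En(F)&\le C\sum_{\rho=\{T,T'\}}p_\rho\,\bigl(g(T)-g(T')\bigr)^2+C\,\frac{k^8}{n}\\
&\le C\,\frac{k^{1/2}}{n^{1/2}}\,\En_k(g)+C\,\frac{k^8}{n}.
\end{align*}
Since $z>7/10$ in both cases, we conclude that
\begin{equation}
\label{eq:final-energy}
\Av\,\En(F)\le C'_\eta\bigl(n^{-1/2}k^{-1/5}+k^8n^{-1}\bigr)\le C''_\eta\,n^{-1/2-1/85}.
\end{equation}

To bound the variance, we extend $\sigma$ to a function $\widetilde\sigma$ of a marked facet. In type $A_n$, contract all sides except $0,1,2,3$. Use Definition~\ref{def:sigma} if the resulting quadrilateral has a diagonal, and put $\widetilde\sigma=0$ otherwise. In types $B_n$ and $D_n$, put $\widetilde\sigma=1$ if the short arc of some diagonal of $D(X)$ contains the mark $1$ followed counterclockwise by the mark $2$. Put $\widetilde\sigma=-1$ if this holds with the marks reversed, and $\widetilde\sigma=0$ otherwise. The first two possibilities exclude each other, because the maximal such arcs are disjoint.

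Whenever $\tau(X)$ has codimension $0$, we have $F(X)=g(\tau(X))$ and $\widetilde\sigma(X)=\sigma(\tau(X))$. By Lemmas~\ref{lem:fibers} and~\ref{lem:uniform}(ii), a random marked facet fails this condition with probability $O(k^4n^{-1/2})=o(1)$. Together with Lemma~\ref{lem:uniform}(i), this gives
\begin{equation}
\label{eq:close}
\Av\,\|F-\widetilde\sigma\|^2\le C\eta^2+o(1),
\end{equation}
where $C$ does not depend on $\eta$.

We claim that $\Av\Var(\widetilde\sigma)\ge c$. In type $A_n$, this is Lemma~\ref{lem:spread}. In the other types, suppose that the mark $2$ lies $\ell$ steps after the mark~$1$, where $M/3\le\ell\le2M/3$. This has probability bounded below. The maximal arcs of a dissection have total length at most $M$. Therefore at most $M-\ell$ of its $M$ rotations have $\widetilde\sigma=1$, and at most $\ell$ have $\widetilde\sigma=-1$. So, for such a marking, each of the values $\pm1$ is taken on at most two thirds of the facets. Since $\widetilde\sigma=0$ with overall probability $o(1)$, the claim follows.

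Now fix $\eta$ small enough. The claim, \eqref{eq:close}, and the triangle inequality show that $\Av\Var(F)$ is bounded below by a positive constant for large $n$. By \eqref{eq:poincare} and \eqref{eq:final-energy},
\[
\lambda(\Gamma^m(\Phi))\le C\,n^{-1/2-1/85},
\]
and hence $t(\Phi,m)\ge c\,n^{3/2+1/85}$.
\end{proof}

\end{document}
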